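\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DA}{\mathbf{DA}}
\newcommand{\DAct}{\mathbf{DA}_{\mathrm{ct}}}
\newcommand{\DN}{\mathbf{DN}}
\newcommand{\Db}{D^b}
\newcommand{\MN}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Bti}{\mathsf{Bti}}
\newcommand{\Nri}{\mathsf{Nri}}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Hom}{Hom}
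\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Rigidity of the motivic $t$-structure and of Nori motivic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, in characteristic $0$, Voevodsky motivic sheaves carry at most one system of bounded $t$-structures for which inverse images, tensor products and Tate twists are exact, and that if they carry one then they are equivalent to Nori motivic sheaves.
We assume no compatibility with a realization functor and no finiteness property of the heart.
The bare existence of such $t$-structures therefore implies the conservativity conjecture and the standard conjectures.
Unconditionally, we prove that every tensor equivalence between derived categories of Nori motivic sheaves is $t$-exact, and that their six functor formalism has a contractible space of endomorphisms.
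This answers a question of Jacobsen and Terenzi.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\subsection*{Motivation and goal of the paper}

Let $k$ be a subfield of $\C$.
There are two unconditional theories of motivic sheaves over a $k$-variety $X$.
Voevodsky's category $\DAct(X)$ is made from algebraic geometry alone, but is not known to have a $t$-structure.
The abelian category $\MN(X)$ of Nori motivic sheaves is made with the help of singular cohomology.
They are related by a realization functor
\[
\Nri_X^* \colon \DAct(X) \to \Db(\MN(X)),
\]
which is expected to be an equivalence.

An abelian category of motives is meant to explain the classical cohomology theories.
Yet the conjecture asserting its existence always has one of them built in: a $t$-structure on $\DAct(k)$ is called motivic when it makes the Betti or the $\ell$-adic realization $t$-exact.
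This is a strong requirement.
It contains the conservativity of the realization, and it supplies the heart with a fibre functor and with the Lefschetz theorems.
One can ask whether it is needed.
Could Voevodsky motives have a good $t$-structure that singular cohomology does not see, so that mixed motives would exist without being Nori's?

A similar question arises inside Nori's theory.
Jacobsen and Terenzi show in \cite[\S~6.2]{JT} that every $t$-exact autoequivalence of the six functor formalism $X \mapsto \Db(\MN(X))$ is trivial, and they ask whether $t$-exactness is automatic.

The goal of this paper is to settle both questions, by showing that in each theory the $t$-structure is forced by the rest of the structure.

\subsection*{History and previous work}

The expected properties of mixed motivic sheaves were listed by Beilinson in \cite{Bei87}.
He later proved that, in characteristic $0$, a motivic $t$-structure implies the standard conjectures \cite{Bei12}.
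Bondarko showed that motivic $t$-structures over fields give motivic $t$-structures over general bases \cite{Bon15}.
Tubach showed that they make all the functors $\Nri_X^*$ equivalences \cite{Tub}.
These three results take the $t$-exactness of a realization as a hypothesis.

On Nori's side, the categories $\MN(X)$ and their six operations are due to Ivorra--Morel \cite{IM} and Terenzi \cite{Ter}.
The $\infty$-categorical enhancement and the functors $\Nri_X^*$ were constructed by Tubach.
They were obtained again in \cite{JT}, where $\Db(\MN(X))$ is identified with Ayoub's category of complexes of geometric origin equivariant under the motivic Galois group.

\subsection*{Main results}

By a \emph{standard $t$-structure} on Voevodsky motivic sheaves we mean a bounded $t$-structure on $\DAct(X)$ for every $k$-variety $X$, such that all inverse image functors are $t$-exact and the hearts contain $\Q$ and $\Q(1)$ and are stable under the tensor product.
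No cohomology theory appears in this definition.

\begin{thm*}[Thm.~\ref{thm:main}]
The following conditions are equivalent.
\begin{enumerate}
\item[(i)] Voevodsky motivic sheaves over $k$-varieties admit a standard $t$-structure.
\item[(ii)] The tensor triangulated category $\DAct(k)$ is equivalent to the bounded derived category of some Tannakian category over $\Q$.
\item[(iii)] The functor $\Nri_X^*$ is an equivalence for every $k$-variety $X$.
\end{enumerate}
Moreover, there is at most one standard $t$-structure.
\end{thm*}

In particular, each of (i) and (ii) implies the conservativity of the Betti realization and the standard conjectures in characteristic $0$ (Corollary~\ref{cor:consequences}).

The main difficulty is to pass from (i) to (ii).
A priori the heart is an arbitrary rigid abelian tensor category, whose objects could have negative dimension or fail to be Schur-finite, and nothing is known about the degrees in which a variety has cohomology.
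We recover from the axioms the properties which are usually borrowed from a realization.

\begin{thm*}[Thm.~\ref{thm:artin}, Thm.~\ref{thm:tann}, Thm.~\ref{thm:efface}]
For any standard $t$-structure, Artin's vanishing theorem holds on affine varieties.
The heart of $\DAct(k)$ is Tannakian, and its Yoneda extensions compute the morphisms in $\DAct(k)$.
\end{thm*}

The first observation is that motivic nearby cycles are automatically $t$-exact, and hence faithful.
This gives Artin vanishing on the affine line.
A pencil of parallel hyperplanes with generic direction gives it in all dimensions.
Degenerations of hypersurfaces then show that every object of the heart is killed by an exterior power.

To pass from (ii) to (iii), we use that extension classes in a Tannakian category are tensor-nilpotent.
As a result the Betti realization is $t$-exact up to a grading.
This grading descends to Nori motives, and we show that Nori motives admit no non-trivial grading.

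The same nilpotence applies unconditionally to Nori's theory.

\begin{thm*}[Thm.~\ref{thm:single}, Cor.~\ref{cor:JT}, Thm.~\ref{thm:contractible}]
Let $X$ and $X'$ be $k$-varieties.
Every tensor triangulated equivalence $\Db(\MN(X)) \simeq \Db(\MN(X'))$ is $t$-exact for the ordinary and for the perverse $t$-structures.
All autoequivalences of the six functor formalism of Nori motivic sheaves are trivial, and its space of endomorphisms is contractible.
\end{thm*}

\subsection*{Related and future work}

Several ideas come from earlier work.
Deforming a hypersurface to a Fermat hypersurface is the method by which Ayoub deduced Schur-finiteness from his conservation conjecture \cite{AyoCons}.
The cellular filtrations of \S~\ref{subsect:efface}, and the proof of the basic lemma by duality, go back to Nori and Beilinson; see \cite[\S~2.5, \S~9.2]{HMS} and \cite{CG}.
The nilpotence of morphisms between objects of opposite parity is due to Kimura and O'Sullivan \cite{Kim}.
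The reconstruction of a space from tensor ideals follows Balmer \cite{Bal}.

We do not construct a standard $t$-structure, and conditions (i)--(iii) remain open.
We also do not obtain the unconditional analogue for Voevodsky motives of the comparison theorem of \cite{JT}, which is asked for there.
We do not know whether a $t$-structure on $\DAct(k)$ alone, compatible with tensor products and Tate twists, would suffice in (i).
Our proof of Artin vanishing uses characteristic $0$.

\subsection*{Structure of the paper}

Section~\ref{sect:tann} treats tensor functors out of derived Tannakian categories.
Section~\ref{sect:recoll} lists the results about motives that we use.
Section~\ref{sect:standard}, the geometric part of the paper, studies an arbitrary standard $t$-structure.
The comparison with Nori's theory is carried out in Section~\ref{sect:comp}.
Section~\ref{sect:rigid} proves the rigidity of Nori motivic sheaves and depends only on the first two sections.

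\section*{Notation and conventions}
\addcontentsline{toc}{section}{Notation and conventions}

\subsection*{Categories}
\begin{itemize}
\item All categories and functors are $\Q$-linear.
Tensor triangulated categories are homotopy categories of stably symmetric monoidal $\infty$-categories.
\item A \emph{tensor functor} is an exact symmetric monoidal functor.
It is assumed to have an $\infty$-categorical enhancement only in \S~\ref{subsect:endo}.
\item A morphism $f$ is \emph{nilpotent} if $f^{\otimes n} = 0$ for some $n$.
We write $\langle M \rangle$ for the thick tensor ideal generated by $M$.
\end{itemize}

\subsection*{Varieties and motives}
\begin{itemize}
\item Varieties are reduced, separated and of finite type over a field.
\item $\DA(X)$ is the category of \'etale motivic sheaves with rational coefficients, and $\DAct(X)$ is its subcategory of constructible (equivalently, compact) objects.
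\item For $a \colon X \to \Spec(K)$ we write $\RG(X,-) = a_*$, $h(X) = a_*\Q$ and $h_c(X) = a_!\Q$.
For $Z \subset X$ closed, with open complement $j$, we write $h(X,Z) = \RG(X,j_!\Q)$.
\end{itemize}

\section{Tannakian $t$-structures}\label{sect:tann}

In this section we show that a tensor functor out of the derived category of a Tannakian category is conservative, and $t$-exact up to a grading.

\begin{defn}\label{defn:tann}
A \emph{tensor $t$-structure} on a tensor triangulated category $\cD$ is a bounded $t$-structure whose heart $\cA$ contains the unit and is stable under $\otimes$.
We call it \emph{Tannakian} if moreover:
\begin{enumerate}
\item[(T1)] $\cA$ is a Tannakian category over $\Q$, not necessarily neutral;
\item[(T2)] for all $M \in \cD$ and $i \in \mathbb{Z}$, there are $V \in \cA$ and a morphism $V[-i] \to M$ which is surjective on $H^i$.
\end{enumerate}
\end{defn}

For any tensor $t$-structure and any $V \in \cA$, the functor $V \otimes -$ is $t$-exact, so $H^*$ satisfies the K\"unneth formula.
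If $V \in \cA$ is dualizable, then $V^\vee \otimes -$ is both left and right adjoint to a $t$-exact functor, so $V^\vee \in \cA$.

The bounded derived category of a Tannakian category satisfies (T2): take for $V$ the $i$-cocycles of a complex.
Conversely, (T2) implies the following effaceability property:
\begin{equation}\label{eq:efface}
\text{every } f \colon V \to P \text{ with } V \in \cA,\ P \in \cD^{\leq -1} \text{ is killed by an epimorphism } V' \to V \text{ of } \cA.
\end{equation}
To see this, apply (T2) to the fibre of $f$, whose $H^0$ surjects onto $V$.
By \cite[Prop.~3.1.16]{BBD}, the groups $\Hom(V,W[n])$ for $V, W \in \cA$ are then the Yoneda extension groups of $\cA$.

\begin{lem}\label{lem:nilp}
For a Tannakian $t$-structure, every $f \colon V \to P$ with $V \in \cA$ and $P \in \cD^{\leq -1}$ is nilpotent.
\end{lem}
\begin{proof}
By \eqref{eq:efface}, $f$ factors through a morphism $V \to W[1]$ with $W \in \cA$.
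It suffices to treat the corresponding morphism $\xi \colon \Q \to E[1]$, where $E = V^\vee \otimes W$.
The power $\xi^{\otimes n}$ is invariant under the symmetric group, so it factors through $\Sym^n(E[1]) = (\Lambda^n E)[n]$.
This object is zero for large $n$.
\end{proof}

\begin{prop}\label{prop:simple}
If $\cD$ has a Tannakian $t$-structure, then $\langle M \rangle = \cD$ for every $M \neq 0$.
\end{prop}
\begin{proof}
After a shift, the highest non-zero cohomology object of $M$ is $V = H^0M$.
The connecting morphism $V \to (\tau_{<0}M)[1]$ is nilpotent by Lemma~\ref{lem:nilp}, and it becomes invertible in $\cD/\langle M \rangle$.
Hence $W = V^{\otimes n}$ lies in $\langle M \rangle$ for some $n$.
Since $\dim W \neq 0$, the unit is a direct summand of $W \otimes W^\vee$.
\end{proof}

\begin{prop}\label{prop:functor}
Let $F \colon \cD \to \cD'$ be a tensor functor between categories with Tannakian $t$-structures.
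\begin{enumerate}
\item The functors $H^nF$ are exact on $\cA$ and vanish on $\cA$ for odd $n$.
Their direct sum is faithful on $\cA$.
\item There is a decomposition, natural in $M \in \cD$,
\[
H^n(FM) = \bigoplus_i H^n(FM)^{(i)}, \qquad H^n(FM)^{(i)} \simeq H^{n-i}F(H^iM).
\]
The summand of index $i$ is the image of $H^nF(V[-i])$, for any $V[-i] \to M$ as in (T2).
Indices add under the K\"unneth isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
In a Tannakian category the tensor powers of a non-zero morphism are non-zero.
Hence $H^*F$ kills all nilpotent morphisms.

(1) The connecting morphism of a short exact sequence in $\cA$ is nilpotent by Lemma~\ref{lem:nilp}, which gives exactness.
Faithfulness follows from Proposition~\ref{prop:simple}.
If $\Lambda^N V = 0$, then the Koszul rule gives $\Sym^N(H^nFV) = 0$ for odd $n$, and so $H^nFV = 0$.

(2) Choose $V[-i] \to M$ as in (T2), and let $W$ be the kernel of $V \to H^iM$.
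The composite $W[-i] \to M$ factors through $\tau_{<i}M$, so it is nilpotent by Lemma~\ref{lem:nilp}.
By (1), the morphism $H^{n-i}F(V) \to H^n(FM)$ therefore descends to
\[
s_i \colon H^{n-i}F(H^iM) \to H^n(FM).
\]
By passing to $V \oplus V'$, one sees that $s_i$ is compatible with every morphism $V'[-i] \to M$ with $V' \in \cA$.
Thus $s_i$ is independent of the choice, natural in $M$, and compatible with tensor products.

It remains to see that $\sum_i s_i$ is invertible.
Let $H^bM$ be the highest non-zero cohomology object.
The connecting morphism of the triangle $\tau_{<b}M \to M \to (H^bM)[-b]$ is nilpotent.
So $H^nF$ turns this triangle into a short exact sequence, which is split by $s_b$.
We conclude by induction on the amplitude of $M$.
\end{proof}

\section{Recollections on motivic sheaves}\label{sect:recoll}

\subsection{Voevodsky motives and nearby cycles}

We use freely the six operations on $\DAct$, with base change, purity, Verdier duality and continuity \cite{AyoThesis,AyoEt,CD}.
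The stalk functors $x^* \colon \DAct(X) \to \DAct(\kappa(x))$, for all points $x$ of the scheme $X$, are jointly conservative.
Over a field $K$ of characteristic $0$, all objects of $\DAct(K)$ are dualizable and the unit has endomorphism ring $\Q$.
The Tate twists of the motives of smooth projective varieties generate $\DAct(K)$ as a thick subcategory.

Let $f \colon Y \to \A^1_K$ be a projective morphism, with generic fibre $Y_\eta$ and fibre $Y_0$ over the origin.
Ayoub's nearby cycle functor $\Psi_f \colon \DAct(Y_\eta) \to \DAct(Y_0)$ is constructed in \cite[\S\S~3.5--3.6]{AyoThesis}; see also \cite[\S\S~10--11]{AyoEt}.
For $f = \mathrm{id}$ we write it as $\Psi \colon \DAct(K(t)) \to \DAct(K)$.
We need the following properties, proved in these references.
\begin{enumerate}
\item[($\Psi$1)] $\Psi$ is a tensor functor.
\item[($\Psi$2)] Let $j$ and $i$ be the inclusions of the generic and closed points of $\Spec(\mathcal{O}_{\A^1,0})$, and let $e_n$ be the $n$-th power map.
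In $\DA(K)$ we have
\[
\Psi M = \colim_n \colim_m \, i^*j_*(e_n^*M \otimes \mathcal{L}og_m).
\]
Both colimits are filtered, and $\mathcal{L}og_m$ is an iterated extension of $\Q, \Q(-1), \dots, \Q(-m)$.
In particular there is a natural morphism $i^*j_*M \to \Psi M$.
For $V \in \DAct(K)$, the composite $V \to i^*j_*V_{K(t)} \to \Psi V_{K(t)}$ is invertible.
\item[($\Psi$3)] We have $\Psi h(Y_\eta) = \RG(Y_0,\Psi_f\Q)$.
The object $\Psi_f\Q$ restricts to $\Q$ on the open subset of $Y_0$ along which $f$ is smooth.
\end{enumerate}
Using the parameters $t$, $t-1$ and $1/t$, we obtain functors $\Psi_0$, $\Psi_1$ and $\Psi_\infty$.

\subsection{Nori motives}\label{subsect:nori}

Let $K$ be a subfield of $\C$, with Betti realization $\Bti_K^*$.
The category $\MN(K)$ of Nori motives is the universal abelian category through which $H^0\Bti_K^*$ factors as a homological functor followed by a faithful exact functor $\iota$ \cite[\S~2]{IM}.
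It does not depend on the complex embedding \cite[Prop.~6.11]{IM}, and it is Tannakian with fibre functor $\iota$.
We have $\Bti_K^* = \iota \circ \Nri_K^*$, and the universal homological functor is $H^0\Nri_K^*$.

Let $\DAct(K)^0$ consist of the motives whose Betti realization is concentrated in degree $0$.
\begin{enumerate}
\item[(N1)] Every Nori motive is a subquotient of $\Nri_K^*M$ for some $M \in \DAct(K)^0$ \cite[Thm.~1.12]{Ter}.
\item[(N2)] A simple Nori motive $V$ is pure of some weight $w = w(V)$, and $V^\vee \simeq V(w)$.
Indeed, pure Nori motives are Andr\'e motives \cite[Thm.~6.4.1]{Ara}, and these are polarizable.
\item[(N3)] If $V$ is pure of weight $w$ and $w + n > 0$, then $\Hom(\Q,V[n]) = 0$.
This is the orthogonality axiom for the weight structure of \cite[Cor.~6.27]{IM}.
\item[(N4)] There is a non-split extension of $\Q$ by $\Q(1)$.
An example is $H^1(\mathbb{G}_m,\{1,2\})(1)$, whose Hodge structure is non-split.
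\end{enumerate}

We also need the following results of Tubach \cite{Tub}.
Write $\DN(X) = \mathrm{Ind}\,\Db(\MN(X))$.
\begin{enumerate}
\item[(N5)] The categories $\Db(\MN(X))$ have ordinary $t$-structures, for which inverse images and tensor products are $t$-exact.
They satisfy continuity.
\item[(N6)] Let $\mathcal{N}_X = \Nri_{X,*}\Q$, a commutative algebra in $\DA(X)$.
Then $\DN(X) = \mathrm{Mod}_{\mathcal{N}_X}(\DA(X))$, and $\mathcal{N}_X$ is the inverse image of $\mathcal{N}_{\Q} \in \DA(\Q)$.
\end{enumerate}

\section{Standard $t$-structures on Voevodsky motives}\label{sect:standard}

Throughout this section we fix a standard $t$-structure over $k$.
The letter $K$ denotes an arbitrary finitely generated extension of $k$.
Our aim is to show that the induced $t$-structure on $\DAct(K)$ is Tannakian.

\subsection{Exactness of nearby cycles}

By continuity, the $t$-structures extend to $K$-varieties and to their local schemes, with the same properties.
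An object lies in degrees $\leq 0$, or in degrees $\geq 0$, if and only if all its stalks do.
It follows that extensions by zero are $t$-exact.
So are finite direct images, since their stalks become sums of stalks after a finite field extension.
All direct images are left $t$-exact, by adjunction.

Let $\cA(K)$ be the heart of $\DAct(K)$.
It is a rigid abelian tensor category whose unit has endomorphism ring $\Q$.
Duality exchanges the degrees $\leq n$ with the degrees $\geq -n$.
An exact tensor functor between two such abelian categories is faithful \cite[Prop.~1.19]{DM}.
This applies to extension of the base field, and also to nearby cycles.

\begin{lem}\label{lem:psi}
The functor $\Psi \colon \DAct(K(t)) \to \DAct(K)$ is $t$-exact, and it is faithful on the heart.
\end{lem}
\begin{proof}
Let $M \in \cA(K(t))$.
The objects $e_n^*M \otimes \mathcal{L}og_m$ lie in the heart, and $i^*j_*$ is left $t$-exact.
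So all the terms of the colimit in ($\Psi$2) lie in degrees $\geq 0$.
If $P \in \DAct(K)^{\leq -1}$, then $\Hom(P,\Psi M) = 0$, because $P$ is compact.
Thus $\Psi M$ lies in degrees $\geq 0$.
The same holds for $\Psi(M^\vee)$, which is $(\Psi M)^\vee$ by ($\Psi$1).
Hence $\Psi M \in \cA(K)$.
\end{proof}

\subsection{Artin vanishing}

\begin{lem}\label{lem:line}
If $F \in \DAct(\A^1_K)^{\leq 0}$, then $\RG(\A^1_K,F)$ lies in degrees $\leq 1$.
\end{lem}
\begin{proof}
We may assume that $F$ lies in the heart.
Choose a dense open immersion $v \colon U \to \A^1_K$ such that $v^*F$ is dualizable, and let $L$ be its dual, which lies in the heart.
Objects of the heart with finite support have cohomology only in degree $0$, so we may assume that $F = v_!L^\vee$.

Let $u \colon \A^1_K \to \PP^1_K$ and $i \colon \{\infty\} \to \PP^1_K$ be the inclusions.
Set $j = uv$ and $G = u_!v_*L$.
By Verdier duality,
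\[
\RG(\A^1_K,F)^\vee = \RG(\PP^1_K,G)(1)[2].
\]
We must therefore show that $\RG(\PP^1_K,G)$ lies in degrees $\geq 1$.
It lies in degrees $\geq 0$, since $G$ does.
So it suffices to show that $\Hom(V_{\PP^1},G) = 0$ for all $V \in \cA(K)$.

The third term of the triangle $G \to j_*L \to i_*i^*j_*L$ lies in degrees $\geq 0$.
Hence $\Hom(V_{\PP^1},G)$ is the group of morphisms $\phi \colon V_U \to L$ for which the induced morphism $V \to i^*j_*L$ vanishes.
Let $\phi$ be such a morphism.
By ($\Psi$2), $\Psi_\infty(\phi_\eta)$ is identified with the composite $V \to i^*j_*L \to \Psi_\infty L_\eta$, so it is zero.
By Lemma~\ref{lem:psi}, $\phi_\eta = 0$.
Thus $\phi$ vanishes on a dense open subset, and so it factors through $z_*z^!L$ for some finite closed subscheme $z \colon Z \to U$.
Since $L$ is dualizable, purity gives $z^!L = z^*L(-1)[-2]$, which lies in degree $2$.
Therefore $\phi = 0$.
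\end{proof}

\begin{thm}\label{thm:artin}
Let $X$ be an affine $K$-variety of dimension $\leq n$, and let $F \in \DAct(X)^{\leq 0}$.
Then $\RG(X,F)$ lies in degrees $\leq n$.
\end{thm}
\begin{proof}
By Noether normalization, we may assume that $X = \A^n_K$.
We argue by induction on $n$, for all $K$ at once; the case $n = 0$ is trivial.
Let $K' = K(a_1,\dots,a_n)$ be purely transcendental, and consider
\[
\pi \colon \A^n_{K'} \to \A^1_{K'}, \qquad x \mapsto \textstyle\sum_i a_ix_i.
\]
We claim that for every point $s$ of $\A^1_{K'}$, closed or not,
\begin{equation}\label{eq:bc}
s^*\pi_*F_{K'} = \RG(\pi^{-1}(s),F).
\end{equation}
Since $\pi^{-1}(s) \simeq \A^{n-1}_{\kappa(s)}$, the claim and the inductive hypothesis place $\pi_*F_{K'}$ in degrees $\leq n-1$.
Lemma~\ref{lem:line} then places $\RG(\A^n_K,F)_{K'}$ in degrees $\leq n$, and the theorem follows.

To prove the claim, let $j \colon \A^n_K \to \PP^n_K$ be the complement of $\{x_0 = 0\}$.
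Given a $K[a_1,\dots,a_n]$-scheme $S$ with a function $b$, set
\[
\cH_S = \{\textstyle\sum_i a_ix_i = bx_0\} \subset \PP^n_K \times_K S.
\]
Let $q_S \colon \cH_S \to \PP^n_K$ be the projection, and let $j_S$ be the inclusion of $q_S^{-1}(\A^n_K)$.

Suppose that $S$ is smooth over $K[a_1,\dots,a_n]$.
The differential of the equation of $\cH_S$ relative to $\PP^n_K$ is $\sum_i x_i\,da_i - x_0\,db$.
It does not vanish where $x_0 = 0$, because the $da_i$ are linearly independent.
So $q_S$ is smooth along $\{x_0 = 0\}$, whatever the function $b$.
Consequently
\begin{equation}\label{eq:bc2}
q_S^*j_*F \xrightarrow{\sim} j_{S,*}\,q_S^*F.
\end{equation}
Indeed, this is smooth base change near $\{x_0 = 0\}$, and it is trivial elsewhere.

By continuity, \eqref{eq:bc2} also holds when $S$ is a localization of such a smooth scheme.
This applies to $S = \A^1_{K'}$, with coordinate $b$.
It also applies to $S = \Spec(\kappa(s))$, because $\kappa(s)/K'$ is separable.
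Now $\pi_*F_{K'}$ is the direct image of $q_S^*j_*F$ under the proper morphism $\cH_S \to S = \A^1_{K'}$.
By proper base change, its stalk at $s$ is $\RG(\cH_s,q_s^*j_*F)$.
By \eqref{eq:bc2} for $S = \Spec(\kappa(s))$, this is the right-hand side of \eqref{eq:bc}.
\end{proof}

\subsection{Finite-dimensionality}

Call $V \in \cA(K)$ \emph{even} if $\Lambda^nV = 0$ for some $n$.
Even objects are stable under subquotients, extensions, tensor products and duals.
Let $\cC(K) \subset \DAct(K)$ consist of the objects all of whose cohomology objects are even.
This is a thick subcategory, stable under tensor products, duals and Tate twists.

A faithful exact tensor functor preserves and detects evenness.
Hence membership in $\cC(K)$ can be tested after a finite extension of $K$.
For the same reason, Lemma~\ref{lem:psi} gives
\begin{equation}\label{eq:psiC}
M \in \cC(K(t)) \iff \Psi M \in \cC(K).
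\end{equation}

\begin{thm}\label{thm:tann}
We have $\cC(K) = \DAct(K)$, and $\cA(K)$ is Tannakian.
\end{thm}
\begin{proof}
The second assertion follows from the first by Deligne's criterion \cite[Thm.~7.1]{Del}: a rigid abelian tensor category over a field of characteristic $0$ is Tannakian if all its objects are even.

Let $C$ be a smooth projective connected curve with a rational point $c$.
Recall that
\[
h(C) = \Q \oplus h^1 \oplus \Q(-1)[-2], \qquad h^1 \simeq (h^1)^\vee(-1)[-2],
\]
and that $\Sym^N h^1 = 0$ for large $N$ \cite{Kim}.
The object $h^1$ is a summand of $h(C \setminus \{c\})$, so it lies in degrees $\leq 1$ by Theorem~\ref{thm:artin}.
By self-duality, $h^1[1]$ lies in the heart, and it is even.
Thus $h(C) \in \cC(K)$.

Over a field containing enough roots of unity, the motives of Fermat hypersurfaces lie in the thick tensor subcategory generated by motives of curves.
This follows from the inductive structure of Shioda--Katsura \cite{SK}.
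So these motives lie in $\cC(K)$ for every $K$.

We now show by induction on $d$ that $h_c(X) \in \cC(K)$ for every $K$-variety $X$ of dimension $d$.
The case $d = 0$ is clear.
By resolution of singularities and localization, we may assume that $X$ is smooth, projective and connected.
Choose a reduced hypersurface $Y_0 = \{P = 0\} \subset \PP^{d+1}_K$, of degree $m$ say, which has a smooth dense open subset $U$ in common with $X$.
Consider the pencil
\[
f \colon Y = \{(1-t)P + t\textstyle\sum_i x_i^m = 0\} \to \A^1_K.
\]
By ($\Psi$3), $\Psi_1h(Y_\eta)$ is the motive of a Fermat hypersurface.
Applying \eqref{eq:psiC} at $t = 1$ and then at $t = 0$, we get
\[
\RG(Y_0,\Psi_f\Q) = \Psi_0h(Y_\eta) \in \cC(K).
\]
The morphism $f$ is smooth along $u \colon U \to Y_0$, so $u^*\Psi_f\Q = \Q$.
Hence the canonical morphism $u_!\Q \to u_*\Q$ factors through $\Psi_f\Q$.
It follows that $h_c(U) \to h(U)$ is zero in the Verdier quotient $\DAct(K)/\cC(K)$.

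On the other hand, this morphism is the composite $h_c(U) \to h(X) \to h(U)$.
Up to shift and twist, the cones of these two arrows are $h_c(X \setminus U)$ and its dual.
By the inductive hypothesis, both arrows are invertible in the quotient.
So $h(X)$ is zero in the quotient, as required.
\end{proof}

\subsection{Effaceability}\label{subsect:efface}

\begin{lem}\label{lem:basic}
Let $X$ be an affine $K$-variety of dimension $\leq n$, and let $Z_0 \subset X$ be closed of dimension $< n$.
There is a closed $Z \supset Z_0$ of dimension $< n$ such that $h(X,Z) \in \cA(K)[-n]$.
\end{lem}
\begin{proof}
The case $n = 0$ is clear, and if $\dim X < n$ we take $Z = X$.
Otherwise, enlarge $Z_0$ so that $X \setminus Z_0$ is smooth of pure dimension $n$.
By resolution of singularities, there are a smooth projective variety $\tilde X$ of pure dimension $n$, a reduced strict normal crossing divisor $D + E$ on it, and a proper morphism $p \colon \tilde X \setminus D \to X$, such that $p$ is an isomorphism over $X \setminus Z_0$ and $p^{-1}(Z_0) = E \setminus D$.

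Choose a general very ample divisor $H$, so that $D + E + H$ has strict normal crossings.
Set $B = E \cup H$ and $Z = Z_0 \cup p(H \setminus D)$.
Proper base change gives $h(X,Z) = h(\tilde X \setminus D, B \setminus D)$.
Poincar\'e duality for normal crossing pairs, a consequence of purity, then gives
\[
h(X,Z)^\vee \simeq h(\tilde X \setminus B, D \setminus B)(n)[2n].
\]
Both $X$ and $\tilde X \setminus B$ are affine.
By Theorem~\ref{thm:artin}, both $h(X,Z)$ and $h(\tilde X \setminus B, D \setminus B)$ lie in degrees $\leq n$.
So $h(X,Z)$ lies in degree $n$.
\end{proof}

\begin{thm}\label{thm:efface}
The $t$-structure on $\DAct(K)$ satisfies (T2), and hence is Tannakian.
\end{thm}
\begin{proof}
Let $\Q[\mathrm{Aff}]$ be the $\Q$-linear additive envelope of the category of affine $K$-varieties.
The functor $h$ extends to a contravariant triangulated functor on bounded complexes in $\Q[\mathrm{Aff}]$.

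The category $\DA(K)$ is obtained from complexes of presheaves on smooth affine varieties by localizing and inverting $\Q(1)$.
Every complex of presheaves is a filtered homotopy colimit of bounded complexes of finite sums of representables.
By compactness and duality, every object of $\DAct(K)$ is therefore a direct summand of a Tate twist of $h(X_\bullet)$, for some bounded chain complex $X_\bullet$ in $\Q[\mathrm{Aff}]$.
Property (T2) passes to twists and summands, so it suffices to treat $M = h(X_\bullet)$.

Only finitely many varieties and morphisms of varieties occur in $X_\bullet$.
Let $N$ bound the dimensions of these varieties.
On each of them we choose a filtration by closed subvarieties
\[
\emptyset = F_{-1}X \subset F_0X \subset \dots \subset F_NX = X
\]
with $\dim F_jX \leq j$ and $h(F_jX,F_{j-1}X) \in \cA(K)[-j]$, in such a way that the morphisms occurring in the differentials respect the filtrations.
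This is done with Lemma~\ref{lem:basic}, by descending induction on the degree in $X_\bullet$ and then on $j$.
At each step, $Z_0$ is the closure of the union of the images of the subvarieties $F_{j-1}$ chosen in the preceding degree.
We obtain complexes $F_jX_\bullet$.

Let $T$ be the total complex of
\[
\bigoplus_{j=1}^N F_{j-1}X_\bullet \xrightarrow{\ \mathrm{incl} - \mathrm{id}\ } \bigoplus_{j=0}^N F_jX_\bullet.
\]
It is homotopy equivalent to $X_\bullet$.
Give the index $n + j$ to the summand $F_{j-1}X_n$ on the left and to the summand $F_jX_n$ on the right.
The summands of index $\leq i$ form a subcomplex $T_{\leq i}$, and
\[
h(T_{\leq i}/T_{\leq i-1}) = \bigoplus_{n+j=i} h(F_jX_n,F_{j-1}X_n)[-n] \in \cA(K)[-i].
\]
Thus, in the triangle $h(T/T_{\leq i-1}) \to M \to h(T_{\leq i-1})$, the first term lies in degrees $\geq i$ and the last term lies in degrees $< i$.
Put $V = H^ih(T/T_{\leq i-1})$.
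The composite $V[-i] \to h(T/T_{\leq i-1}) \to M$ is surjective on $H^i$.
\end{proof}

\section{The comparison theorem}\label{sect:comp}

No realization functor was used in Section~\ref{sect:standard}.
We now bring in the Betti realization, first over a field.

\begin{prop}\label{prop:field}
Let $K$ be a subfield of $\C$.
For any Tannakian $t$-structure on $\DAct(K)$, the functor $\Nri_K^*$ is a $t$-exact equivalence.
\end{prop}
\begin{proof}
Let $\cA$ be the heart.
Apply Proposition~\ref{prop:functor}(2) to $\Bti_K^*$.
It lifts the homological functor $H^0\Bti_K^*$ to graded vector spaces.
By the universal property of $\MN(K)$, the functor $\iota$ lifts to graded vector spaces as well.

Each graded piece of $H^0\Bti_K^*M$ is the image of a linear map induced by a morphism in $\DAct(K)$, so it is a Nori submotive.
Thus $H^0\Nri_K^*M$ is a direct sum of homogeneous motives.
The same is then true of its subquotients, that is, of all Nori motives.
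The grading is compatible with tensor products on the image of $\DAct(K)^0$, and hence on all of $\MN(K)$ by (N1).

The unit has degree $0$.
The extension in (N4) is indecomposable, hence homogeneous, so $\Q(1)$ has degree $0$.
If $V$ is simple of degree $d$, then (N2) gives $-d = d$.
So all Nori motives have degree $0$.

For $V \in \cA$, the space $H^n\Bti_K^*V = H^0\Bti_K^*(V[n])$ is homogeneous of degree $-n$ by construction.
It therefore vanishes for $n \neq 0$.
This shows that $\Bti_K^*$ and $\Nri_K^*$ are $t$-exact.

By Proposition~\ref{prop:functor}(1), the Betti realization is faithful on $\cA$.
The universal property of $\MN(K)$, applied to $H^0 \colon \DAct(K) \to \cA$, now provides a quasi-inverse to $\Nri_K^* \colon \cA \to \MN(K)$.
Finally, in both triangulated categories the morphisms between shifted objects of the heart are Yoneda extensions.
So $\Nri_K^*$ is an equivalence.
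\end{proof}

\begin{thm}\label{thm:main}
Conditions (i), (ii) and (iii) of the Introduction are equivalent, and there is at most one standard $t$-structure.
\end{thm}
\begin{proof}
Under (i), the category $\DAct(k)$ has a Tannakian $t$-structure by Theorem~\ref{thm:efface}.
Under (ii), it has one by transport of structure.
In both cases $\Nri_k^*$ is an equivalence by Proposition~\ref{prop:field}.
Hence the unit $\Q \to \mathcal{N}_k$ is invertible, and (iii) follows from (N6).
Conversely, (iii) implies (i) by (N5), and it implies (ii) because $\MN(k)$ is Tannakian.

A standard $t$-structure is determined by the $t$-structures it induces over the finitely generated extensions $K$ of $k$.
Each such $K$ admits a complex embedding, not necessarily extending that of $k$.
By Theorem~\ref{thm:efface} and Proposition~\ref{prop:field}, the $t$-structure on $\DAct(K)$ is the one transported from $\Db(\MN(K))$.
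This proves uniqueness.
\end{proof}

\begin{cor}\label{cor:consequences}
Suppose that (i) or (ii) holds for one subfield $k$ of $\C$.
Then, over every subfield $K$ of $\C$:
\begin{enumerate}
\item the functor $\Nri_X^*$ is an equivalence for every $K$-variety $X$;
\item every tensor functor from $\DAct(K)$ to a non-zero category is conservative;
\item Grothendieck's standard conjectures hold.
\end{enumerate}
\end{cor}
\begin{proof}
The functor $\DA(\Q) \to \DA(k)$ is conservative.
Indeed, for $P$ compact, $\Hom(P_k,M_k)$ is a filtered colimit of groups $\Hom(P_U,M_U)$, with $U$ a non-empty smooth $\Q$-variety.
The group $\Hom(P,M)$ injects into each of these, as one sees by restricting to a closed point and taking the trace.
So $\Q \to \mathcal{N}_\Q$ is invertible, and (1) follows from (N6).
Assertion (2) follows from Proposition~\ref{prop:simple}.
By (1), $\DAct(K)$ has a motivic $t$-structure in the sense of \cite{Bei12}, whose main theorem gives (3).
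\end{proof}

\section{Rigidity of Nori motivic sheaves}\label{sect:rigid}

The results of this section are unconditional.

\subsection{Tensor equivalences are $t$-exact}

\begin{prop}\label{prop:nori-field}
Let $K$ and $K'$ be subfields of $\C$.
Every tensor equivalence $\Phi \colon \Db(\MN(K)) \to \Db(\MN(K'))$ is $t$-exact.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:functor}, neither $\Phi$ nor its inverse decreases the total length of the cohomology of an object.
So both preserve it.
For $V$ simple we can therefore write $\Phi V = V'[-d(V)]$, with $V'$ simple and $d(V)$ even.
In particular $\Phi(\Q(1)) = L[-e]$, with $L$ invertible and $e$ even.
Applying $\Phi$ to (N2), we get
\begin{equation}\label{eq:shift}
2d(V) = -w(V)\,e.
\end{equation}
By (N4) we have $\Hom(\Q,L[1-e]) \neq 0$.
Hence $e \leq 0$, and (N3) gives $w(L) \leq e - 1 < 0$.

Let $d'$ and $e' \leq 0$ be the corresponding invariants of $\Phi^{-1}$.
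Then $d'(L) = -e$, and \eqref{eq:shift} for $\Phi^{-1}$ reads $2e = w(L)\,e' \geq 0$.
Thus $e = 0$, and $d(V) = 0$ for all simple $V$.
\end{proof}

Let $X$ be a $k$-variety.
For $x \in X$, continuity gives a stalk functor $x^* \colon \Db(\MN(X)) \to \Db(\MN(\kappa(x)))$.
It is the Verdier quotient by its kernel $\mathfrak{p}_x$, being a filtered colimit of restrictions to locally closed subvarieties.
Set $\supp M = \{x \mid x^*M \neq 0\}$.
The subsets of this form are exactly the constructible subsets of $X$.

\begin{lem}\label{lem:supp}
We have $N \in \langle M \rangle$ if and only if $\supp N \subset \supp M$.
\end{lem}
\begin{proof}
Necessity is clear.
For sufficiency, we use Noetherian induction on the closure $Z$ of $\supp N$.
Let $x$ be a generic point of $Z$; it belongs to $\supp N$, and hence to $\supp M$.
By Proposition~\ref{prop:simple}, the unit lies in $\langle x^*M \rangle$.
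By continuity, there is an open neighbourhood $U$ of $x$ in $Z$, with inclusion $i \colon U \to X$, such that $\Q_U \in \langle i^*M \rangle$.
By the projection formula, $i_!\Q_U \in \langle M \rangle$, and so $i_!i^*N \in \langle M \rangle$.
The cone of $i_!i^*N \to N$ has support $\supp N \setminus U$, so it lies in $\langle M \rangle$ by induction.
\end{proof}

\begin{thm}\label{thm:single}
Let $X$ and $X'$ be $k$-varieties.
Every tensor equivalence $\Phi \colon \Db(\MN(X)) \to \Db(\MN(X'))$ is $t$-exact for the ordinary and for the perverse $t$-structures.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:supp}, the thick tensor ideals of $\Db(\MN(X))$ correspond to the ideals of the Boolean algebra of constructible subsets of $X$.
So the maximal ones are the $\mathfrak{p}_x$.
Hence $\Phi$ induces a bijection $\varphi \colon X \to X'$ with $\supp \Phi M = \varphi(\supp M)$, together with tensor equivalences
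\[
\Db(\MN(\kappa(x))) \simeq \Db(\MN(\kappa(\varphi(x))))
\]
compatible with the stalk functors.
The residue fields embed into $\C$, so these equivalences are $t$-exact by Proposition~\ref{prop:nori-field}.
This settles the case of the ordinary $t$-structure, which is detected on stalks.

We claim that a constructible subset $Z$ is closed if and only if $\Hom(M,N) = 0$ whenever $\supp M \cap Z = \emptyset$ and $\supp N \subset Z$.
Necessity follows from localization.
If $Z$ is not closed, there is a locally closed irreducible curve $C \subset X$ with a closed point $y \notin Z$ such that $C \setminus \{y\} \subset Z$.
Consider the exact sequence of ordinary sheaves, extended by zero to $X$,
\[
0 \to \Q_{C \setminus \{y\}} \to \Q_C \to \Q_y \to 0.
\]
It does not split in the Betti realization, so it gives a non-zero morphism $\Q_y \to \Q_{C \setminus \{y\}}[1]$.
This proves the claim.

It follows that $\varphi$ is a homeomorphism for the Zariski topology, and so it preserves $\dim \overline{\{x\}}$.
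An object $M$ lies in perverse degrees $\leq 0$ if and only if each $x^*M$ lies in degrees $\leq -\dim \overline{\{x\}}$.
Both $\Phi$ and $\Phi^{-1}$ preserve this condition, so $\Phi$ is $t$-exact for the perverse $t$-structures.
\end{proof}

\begin{cor}\label{cor:JT}
Every autoequivalence of the six functor formalism $X \mapsto \Db(\MN(X))$, in the sense of \cite[\S~6.2]{JT}, is trivial.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:single}, it is $t$-exact for the perverse $t$-structures.
Such autoequivalences are shown to be trivial in \cite[\S~6.2]{JT}.
\end{proof}

\subsection{The space of endomorphisms}\label{subsect:endo}

In this subsection, tensor functors are symmetric monoidal $\infty$-functors, and $\Map$ denotes the space of these.

\begin{prop}\label{prop:unique-ext}
Let $H$ be an affine group scheme over $\Q$.
Let $\rho \colon \DAct(k) \to \Db(\Rep H)$ be a tensor functor which sends $\DAct(k)^0$ into the heart.
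Then the space of extensions of $\rho$ along $\Nri_k^*$ is empty or contractible.
\end{prop}
\begin{proof}
Let $F$ be an extension.
For $n \neq 0$, the functor $H^nF$ is exact on $\MN(k)$ by Proposition~\ref{prop:functor}, and it vanishes on the image of $\DAct(k)^0$.
By (N1), it vanishes on $\MN(k)$.
So every extension is $t$-exact.

Let $G$ be the Tannaka dual of $\MN(k)$, and let $\Lambda$ be a classical commutative $\Q$-algebra.
Let $\mathrm{Fib}(\Lambda)$ be the space of tensor functors $\Db(\MN(k)) \to D(\Lambda)$ which send $\MN(k)$ to finite projective modules.
By the universal property of the bounded derived $\infty$-category, this is the groupoid of fibre functors over $\Lambda$, that is, of $G$-torsors.
We claim that
\[
\mathrm{Fib}(\Lambda) \to \mathrm{Real}(\Lambda) := \Map(\DAct(k),D(\Lambda))
\]
is an inclusion of connected components.

Both sides satisfy faithfully flat descent.
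So it suffices to compare the automorphisms of $\Lambda \otimes \iota$, which form the group $G(\Lambda)$, with those of $\Lambda \otimes \Bti_k^*$.
The category $D(\Q)$ is the category of modules over $\mathcal{B}_k = \Bti_{k,*}\Q$ in $\DA(k)$ \cite[Ex.~17.1.7]{CD}.
Hence $D(\Q) \otimes_{\DA(k)} D(\Q)$ is the category of modules over $\Bti_k^*\mathcal{B}_k$.
The automorphisms of $\Lambda \otimes \Bti_k^*$ therefore form the space of commutative algebra morphisms $\Bti_k^*\mathcal{B}_k \to \Lambda$.
The algebra $\Bti_k^*\mathcal{B}_k$ has no cohomology in positive degrees \cite[Cor.~2.105]{AyoHopf}, and the Nori realization identifies its $H^0$ with $\mathcal{O}(G)$ \cite[Thm.~9.1]{CG}.
So this space is $G(\Lambda)$, and the claim is proved.

Extension groups of representations are computed by the cobar complex.
Thus $\Db(\Rep H)$ embeds fully faithfully into $\Tot D(\mathcal{O}(H^\bullet))$.
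Consequently, the $t$-exact tensor functors $\Db(\MN(k)) \to \Db(\Rep H)$ form a union of components of $\Tot \mathrm{Fib}(\mathcal{O}(H^\bullet))$.
Likewise, $\Map(\DAct(k),\Db(\Rep H))$ is a union of components of $\Tot \mathrm{Real}(\mathcal{O}(H^\bullet))$.
Inclusions of components are stable under limits, and their fibres are empty or contractible.
\end{proof}

We regard $\DN$ as an object of the $\infty$-category of $\Q$-linear presentable coefficient systems on $k$-varieties with \'etale descent.
By Drew--Gallauer's theorem \cite[Thm.~7.14]{DG}, $\DA$ is initial in this $\infty$-category.

\begin{thm}\label{thm:contractible}
The space of endomorphisms of the coefficient system $\DN$ is contractible.
\end{thm}
\begin{proof}
Since $\DA$ is initial, this is the space of endomorphisms of $\DN$ under $\DA$.
It is a union of components of the space of all colimit-preserving symmetric monoidal natural transformations $\DN \to \DN$ under $\DA$.

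By (N6), the natural morphism
\[
\DA(X) \otimes_{\DA(k)} \DN(k) \to \DN(X)
\]
is an equivalence for every $X$.
Since $\Spec(k)$ is the final $k$-variety, the latter space is therefore the space of colimit-preserving tensor endofunctors of $\DN(k)$ under $\DA(k)$.
Such functors preserve the dualizable objects, which are the compact ones.
So this is the space of extensions of $\Nri_k^*$ along itself.
It is contractible by Proposition~\ref{prop:unique-ext}.
\end{proof}

\begin{rem}
The same proof applies to any target whose value at $\Spec(k)$ is $\mathrm{Ind}\,\Db(\Rep H)$ and whose realization sends $\DAct(k)^0$ into the heart.
For example, the realization of Nori motivic sheaves into mixed Hodge modules constructed in \cite{Tub} is the only morphism between these two coefficient systems, up to a contractible space of choices.
\end{rem}

\end{document}
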